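# Small balls do not determine measures on Banach spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Preiss and Tišer proved that a finite Borel measure on a separable Banach space is determined by its values on all balls. We show that balls of radius at most 1 do not suffice. In our example the norm is uniformly convex, uniformly smooth and arbitrarily close to a Hilbert norm. The two measures are mutually singular probability measures whose supports can be made arbitrarily small. For the same norm, small balls do not even determine the total mass of a measure.

## 1. The problem and the result

Davies [5] constructed two distinct probability measures on a compact metric space that agree on all balls. After partial results by Hoffmann-Jørgensen [6], Riss [11] and others, Preiss and Tišer [10] proved that this cannot happen in a separable Banach space. Their proof uses balls whose radii tend to infinity. It leaves the following question.

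> **Small ball problem.** If two finite Borel measures on a separable Banach space agree on all balls of radius at most 1, are they equal?

Questions of this kind are surveyed by Christensen [4], and the problem is recorded as open by Buet and Leonardi [2, §1]. The answer is yes in finite dimensions, by the differentiation theorem. It is yes in Hilbert space, by Christensen's small ball theorem [3]. Borell [1] studied the question for Gaussian measures.

The known negative results in Banach spaces concern stronger properties. In Hilbert space the Vitali covering theorem fails (Preiss [9]), and balls do not generate the Borel sets by complements and countable disjoint unions (Keleti and Preiss [8]). Recent work of van Delft [12] concerns determination by balls of all radii in metric spaces.

We answer the small ball problem in the negative.

**Theorem.** *Let $(H,\|\cdot\|)$ be the separable infinite-dimensional real Hilbert space and let $0<\varepsilon\le 1/2$. There is a norm $\|\cdot\|_*$ on $H$ satisfying*

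$$(1-\varepsilon)\|h\|^2\le \frac{\|x+h\|_*^2+\|x-h\|_*^2}{2}-\|x\|_*^2\le(1+\varepsilon)\|h\|^2\qquad(x,h\in H)\tag{1}$$

*such that the following hold for every $\rho>0$.*

*(a) There are mutually singular Borel probability measures, both concentrated on $\{\|x\|_*\le\rho\}$, that agree on every open or closed $\|\cdot\|_*$-ball in $H$ of radius at most 1.*

*(b) There are positive Borel measures, one of mass 1 and one of mass less than $\rho$, that agree on all these balls.*

By (1), the norm is almost isometric to the Hilbert norm, and it is uniformly convex and uniformly smooth of power type 2. So Christensen's theorem fails under arbitrarily small perturbations of the norm. Rescaling (a) gives, for every $R$, two mutually singular probability measures on the unit ball that agree on all balls of radius at most $R$. Thus no bound can be put on the radii in the Preiss–Tišer theorem, even for measures on the unit ball.

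**Method.** Our argument resembles the scheme by which Holmes and Sengupta [7] prove a support theorem for the Gaussian Radon transform. They integrate out a random tail, use disintegration to transfer the vanishing of integrals to the averaged function, and solve the problem for that function. They then pass to the limit along a sequence of tails of summable size.

We also average over tails, but for existence rather than uniqueness, with tails of constant length in place of Gaussian tails. Averaging the indicator of the unit ball over a tail gives a function with values in $[0,1]$. We show that small changes of this function can be prescribed by perturbing the norm. This turns the nonlinear problem of finding the norm into a linear equation, which we solve explicitly. The use of correcting measures of summable mass goes back to Davies [5]. The proof uses none of the theorems cited above.

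## 2. Preliminaries

### 2.1. Tails

Let $S$ be the space of matrices $p=(p_{ic})_{i,c\ge1}$ with finitely many nonzero entries, each entry being a real step function on $[0,1)$ with dyadic breakpoints. Write $|\cdot|$ for the Euclidean norm of a real vector or matrix, and put
$$\|p\|^2=\int_0^1|p(\tau)|^2\,d\tau .$$
We take $H$ to be the completion of $S$. For a set $A$ of columns, $p_A$ is the corresponding submatrix. A *row* is a finitely supported sequence $z=(z_c)$ of dyadic step functions. The matrix whose $i$-th row is $z$ and whose other rows vanish is denoted $z^{[i]}$.

A function $F$ on $S$ is *$n$-symmetric* if its value is unchanged whenever two rows $i,i'>n$ are interchanged for all $\tau$ in some dyadic interval. For such $F$ and a row $z$, define
$$V_zF(p)=F(p+z^{[k]}),$$
where $k>n$ is any index for which the $k$-th row of $p$ vanishes. This does not depend on $k$, and $V_zF$ is again $n$-symmetric. Interchanging two rows on the support of $z'$ shows that

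$$V_zV_{z'}=V_{z+z'}\quad\text{if $z$ and $z'$ have disjoint supports in }[0,1).\tag{2}$$

Given $n$ and $M$, put
$$T_sF(p)=\frac1M\sum_{i=n+1}^{n+M}F(p+s^{[i]}),\qquad P_s=T_s-V_s .$$
The operators $T_s,V_s,P_s$ preserve the class of $(n+M)$-symmetric functions. On this class they commute with one another and with translations by matrices supported in the first $n+M$ rows.

### 2.2. Tame functions

Let $Y$ be an inner product space of parameters, possibly $\{0\}$. A function $F(p,\zeta)$ on an open subset of $S\oplus Y$ is *tame* if it is $C^3$ on finite-dimensional subspaces and there are $C$ and $m$ such that, at every point and for all directions $\mathbf h_j=(h_j,\dot\zeta_j)$,

$$|F|\le C,\qquad |DF[\mathbf h_1]|\le C\|\mathbf h_1\|,\qquad |D^2F[\mathbf h_1,\mathbf h_2]|\le C\|\mathbf h_1\|\|\mathbf h_2\|,\tag{3}$$

$$|D^3F[\mathbf h_1,\mathbf h_2,\mathbf h_3]|\le C\prod_{j=1}^3\|\mathbf h_j\|+C\sum_{A\subset\{1,\dots,m\}}\int_0^1\frac{|h_{1,A}||h_{2,A}||h_{3,A}|}{1+|p_A|^2}\,d\tau .\tag{4}$$

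The best constant in (3) is denoted $\|F\|_{C^2}$. If $h_1=p$, or if $\sup_\tau|h_1(\tau)|\le1$, each integral in (4) is at most $\|h_2\|\|h_3\|$. We use three rules.

**(T1)** Sums and products of tame functions are tame, and $\|FG\|_{C^2}\le4\|F\|_{C^2}\|G\|_{C^2}$. Substituting tame functions for finitely many real parameters of a tame function $F$ gives a tame function. Its $C^2$ norm is at most $C\|F\|_{C^2}$, where $C$ depends only on the substituted functions. These statements follow from the chain rule.

**(T2)** Let $F$ be tame on $S\times O$, with $O\subset Y$ open, and let $s$ range over the open unit ball of a finite-dimensional space of rows. Then $F(p+s^{[i]},\zeta)$ is tame with $(\zeta,s)$ as parameter, with constants independent of $i$. Its $C^2$ norm is at most $2\|F\|_{C^2}$.

Indeed, $\sup_\tau|s(\tau)|\le C\|s\|$ on that space. So the weights in (4) change by a bounded factor, and integrals containing a factor $|\dot s_j|$ are absorbed in the first term of (4). If $F$ is symmetric, the same conclusions hold for $V_sF$, because on each finite-dimensional subspace it equals $F(p+s^{[k]},\zeta)$ for a fixed $k$.

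**(T3)** Let $A$ be a finite set of columns, and let $X$ range over the finitely supported real matrices with columns in $A$. If $\mathcal G(p,X)$ is tame and vanishes for $|X|\ge4$, then $\int_0^1\mathcal G(p,p_A(\tau))\,d\tau$ is tame, with $C^2$ norm at most $4\|\mathcal G\|_{C^2}$.

Indeed, on a finite-dimensional subspace the integral is a finite sum. A direction $h$ becomes $(h,h_A(\tau))$, of norm at most $\|h\|+|h_A(\tau)|$. Expand the products of these bounds. Terms with at most two factors $|h_{j,A}(\tau)|$ are handled by Cauchy–Schwarz. The term with three such factors is integrated only over $\{|p_A|\le4\}$, so it has the form allowed in (4).

The next lemma says that a random row among $M$ rows imitates an empty row.

**Lemma 1.** *Let $F(p,\zeta)$ be tame on $S\times O$, $n$-symmetric in $p$, and zero for $\|p\|\ge2$. Let $s_1,\dots,s_\ell$, with $\ell\ge1$, range over the open unit ball of a finite-dimensional space of rows. Then $P_{s_1}\cdots P_{s_\ell}F$ is a tame function of $(p,\zeta,s_1,\dots,s_\ell)$. Its $C^2$ norm is at most $C_\ell M^{-1/2}$, where $C_\ell$ does not depend on $M$.*

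*Proof.* By (T2), each operator $P_s$ preserves tameness and multiplies the $C^2$ norm by at most 4. So it suffices to prove the estimate for $\ell=1$.

The function $P_sF$ is the average over $n<i\le n+M$ of
$$G_i(p,\zeta,s)=F(p+s^{[i]},\zeta)-V_sF(p,\zeta).$$
These functions are tame uniformly in $i$. They vanish when $\|p\|\ge3$, and $G_i$ also vanishes whenever the $i$-th row of $p$ is zero.

Fix $\|p\|\le3$ and a unit direction $\mathbf h=(h,\dot\zeta,\dot s)$. Let $p_i$ and $h_i$ be the parts of $p$ and $h$ in row $i$. Put $p'=p-p_i$ and $\mathbf h'=(h-h_i,\dot\zeta,\dot s)$. At $p'$, the quantities $G_i$, $DG_i[\mathbf h']$ and $D^2G_i[\mathbf h',\mathbf h']$ all vanish. Integrate their derivatives along the segment from $p'$ to $p$, and then replace $\mathbf h'$ by $\mathbf h$. By (3) and (4) we obtain, at $p$,
$$|G_i|+|DG_i[\mathbf h]|+|D^2G_i[\mathbf h,\mathbf h]|\le C\Big(\|p_i\|+\|h_i\|+\sum_A\int_0^1|h|^2\,e_{i,A}\,d\tau\Big),$$
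where
$$e_{i,A}=\int_0^1\frac{|p_{i,A}|\,dr}{1+|p'_A|^2+r^2|p_{i,A}|^2}\le\arctan\frac{|p_{i,A}|}{\sqrt{1+|p'_A|^2}}\le\frac\pi2\,\frac{|p_{i,A}|}{\sqrt{1+|p_A|^2}} .$$
The sequences $(\|p_i\|)_i$, $(\|h_i\|)_i$ and $(e_{i,A}(\tau))_i$ have $\ell_2$ norm at most 3. Their averages over $M$ indices are therefore at most $3M^{-1/2}$. ∎

### 2.3. Admissible norms

Let $0\le\kappa\le1/2$. A function $q:S\to[0,\infty)$ is *$\kappa$-admissible* if, for some $m$ and $n$:

- **(A1)** $q(tp)=t^2q(p)$ for all real $t$.
- **(A2)** $q$ is $n$-symmetric, and it depends on the columns $c>m$ only through the norm of the submatrix they form.
- **(A3)** $q$ is tame on every shell $\{r_1<\|p\|<r_2\}$ with $0<r_1<r_2<\infty$.
- **(A4)** $\big|\tfrac12D^2q(p)[h,h]-\|h\|^2\big|\le\kappa\|h\|^2$ for $p\ne0$.

Condition (A2) persists when $m$ and $n$ are increased. By homogeneity, it suffices to check (A3) and (A4) on one shell. Euler's identities give

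$$\tfrac12\|p\|^2\le q(p)\le\tfrac32\|p\|^2,\qquad |Dq(p)[h]|\le3\|p\|\|h\|.\tag{5}$$

Also, (1) holds on $S$ with $q,\kappa$ in place of $\|\cdot\|_*^2,\varepsilon$. For linearly independent $x,h$, integrate (A4) along $x+th$. For dependent $x$ and $h\neq0$, the middle expression in (1) equals $q(h)=\frac12D^2q(h)[h,h]$.

Put $\Omega=\{p\in S:1/4<\|p\|<3\}$.

**Lemma 2.** *For every $b>0$ there is $\gamma(b)>0$ with the following property. Let $q$ be $\kappa$-admissible, with $\kappa+b\le1/2$. Let $G:S\to\mathbb R$ be even, satisfy (A2) for some $m,n$, and be tame on $\Omega$ with $C^2$ norm at most $\gamma(b)$ there. Suppose that $B=\{q+G\le1\}$ satisfies*

$$\{\|p\|\le3/4\}\subset B\subset\{\|p\|\le3/2\}.\tag{6}$$

*Then $B=\{q'\le1\}$ for a $(\kappa+b)$-admissible $q'$ with $|q'(p)-q(p)|\le b\|p\|^2$.*

*Proof.* For $0.9<\|p\|<1.1$ and $1/4\le r\le4$, put $L(p,r)=rG(p/\sqrt r)$. Its $C^2$ norm is at most an absolute constant times $\gamma$. It is tame with $r$ as parameter, by the observation following (4).

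For small $\gamma$, the function $r\mapsto r-q(p)-L(p,r)$ has derivative at least $1/2$. By (5), it is negative at $1/4$ and positive at $4$. Let $q'(p)$ be its unique zero. Then $p/\sqrt r\in B$ if and only if $r\ge q'(p)$. By (6), this remains true for $r>0$ outside $[1/4,4]$. So $q'$ extends to $S$ as the square of the Minkowski functional of $B$, and $B=\{q'\le1\}$. The symmetries of $B$ give (A1) and (A2).

By the implicit function theorem, $q'$ is $C^3$ away from 0 on finite-dimensional subspaces. Write $\hat h=(h,Dq'[h])$. Differentiating $q'=q+L(p,q')$ gives
$$\begin{aligned}
(1-\partial_rL)\,Dq'[h]&=Dq[h]+D_pL[h],\\
(1-\partial_rL)\,D^2q'[h_1,h_2]&=D^2q[h_1,h_2]+D^2L[\hat h_1,\hat h_2],\\
(1-\partial_rL)\,D^3q'[h_1,h_2,h_3]&=D^3q[h_1,h_2,h_3]+D^3L[\hat h_1,\hat h_2,\hat h_3]+O\big(\|h_1\|\|h_2\|\|h_3\|\big).
\end{aligned}$$
Hence $q'$ is tame on the shell $0.9<\|p\|<1.1$, and $\|q'-q\|_{C^2}\le C\gamma$ there, with $C$ absolute. For small $\gamma$ this gives the remaining assertions. ∎

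## 3. The inductive step

A *configuration set* is a compact subset $\Sigma$ of a finite-dimensional space of pairs $(y,z)$, where $y\in S$ and $z$ is a row. One should think of $(y,z)$ as the point $y$ together with an ideal tail $z$ placed in an infinitely distant row. A finite signed measure $\mu$ on $\Sigma$ is *$(q,R)$-null* if
$$\int_\Sigma V_z\mathbf 1_{\{q\le r^2\}}(x+y)\,d\mu(y,z)=0\qquad\text{for all }x\in S,\ 0<r\le R .$$

Null measures are easy to find, but they are not measures on $H$. The next proposition replaces the ideal tail by an actual random vector. The cost is a short new tail, a small correcting measure, and a small change of the norm.

**Proposition 3.** *Let $q$ be $\kappa$-admissible, $0<b\le\frac12-\kappa$ and $1<R'<R\le2$, and let $\Sigma$ be a configuration set. There are a $(\kappa+b)$-admissible $q'$ with $|q'(p)-q(p)|\le b\|p\|^2$, a configuration set $\Sigma'$, and a Markov kernel $\mathsf A$ and a signed kernel $\mathsf C$ from $\Sigma$ to $\Sigma'$, such that:*

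1. *If $\mu$ is $(q,R)$-null, then $(\mathsf A+\mathsf C)\mu$ is $(q',R')$-null.*
2. *Each $\mathsf C(y,z;\cdot)$ has total mass 0 and total variation at most $b$.*
3. *Both kernels send $(y,z)$ to pairs $(y',z')$ with $\|y'\|^2+\|z'\|^2\le\|y\|^2+\|z\|^2+2b^2$.*
4. *Under $\mathsf A$, we have $\|z'\|=\sqrt2\,b$, and the $c$-th column of $y'-y$ has norm $\|z_c\|$ for every $c$.*

*Proof.* Choose $m,n\ge1$ as in (A2), so large that for all $(y,z)\in\Sigma$ both $y$ and $z$ lie in the first $m$ columns and $y$ lies in the first $n$ rows. Split matrices by columns as
$$p=(v,d,w,o).$$
Here $v$ consists of the first $m$ columns, $d$ of the next 9, $w$ of a further finite block whose size is fixed in Step 2, and $o$ of the rest. The constants will be chosen in the order $\delta,a,N,K,M$.

### Step 1. A random threshold

For $u\in\mathbb R^8$ and $\sigma\in\mathbb R$ put
$$\eta(u)=\frac18\sum_{j=1}^8\sin2\pi u_j,\qquad \Psi(\sigma)=\operatorname{Leb}\{u\in[0,1]^8:\eta(u)\le\sigma\}.$$
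The characteristic function of $\eta$ is $J_0(t/8)^8=O(|t|^{-4})$, where $J_0$ is the Bessel function. Hence $\Psi\in C^3(\mathbb R)$. We have $\Psi=0$ on $(-\infty,-1]$ and $\Psi=1$ on $[1,\infty)$. Also $\Psi'>0$ on $(-1,1)$, since each summand of $\eta$ has a density bounded below on its range.

Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to 1 on $(-\infty,1]$ and to 0 on $[2,\infty)$. Define a probability measure on $[0,1)$ by
$$\Lambda_w(d\tau)=\frac{\chi(|w(\tau)|^2-\|w\|^2)}{Z(w)}\,d\tau ,$$
where $Z(w)$ is the normalizing constant. Markov's inequality gives $Z(w)\ge1/(1+\|w\|^2)$. Define $\Lambda_d$ in the same way. *These measures do not change when a zero row is replaced by a row that is constant in $\tau$.*

Let $\omega(u)=(1,u)/\sqrt{1+|u|^2}\in\mathbb R^9$. Choose a smooth even map $\phi:\mathbb R^9\to\mathbb R^8$, compactly supported away from 0, such that
$$\phi(\varrho\,\omega(u))=u\qquad\text{for }b/2\le\varrho\le2,\ u\in[0,1]^8 .$$
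It is obtained by cutting off the map $(x_0,x')\mapsto x'/x_0$. Writing $d_i$ for the rows of $d$, put
$$U(d)=\int\sum_i\phi(d_i(\tau))\,\Lambda_d(d\tau).$$
If the $k$-th row of $d$ vanishes, then

$$U\big(d+(\varrho\,\omega(u))^{[k]}\big)=U(d)+u\qquad(b/2\le\varrho\le2,\ u\in[0,1]^8).\tag{7}$$

On bounded sets of real matrices $X$, the sum $\sum_i\phi(X_i)$ has locally a bounded number of nonzero terms. So (T1) and (T3) show that the components of $U$ are tame on $\{\|p\|<3\}$, with bounds depending only on $b$.

Put $\lambda=\lambda(p)=\delta(3+\|w\|^2)$. Fix $0<\delta\le1/100$ so small that

$$\|\lambda\cdot\eta(U(d))\|_{C^2}\le\tfrac12\gamma(b)\ \text{ on }\Omega,\qquad R'\sqrt{1+7\delta}\le R.\tag{8}$$

This choice does not depend on the number of columns of $w$.

### Step 2. The averaged function

Put $a=\delta b^2/900$. The rows $z$ occurring in $\Sigma$ are uniformly bounded. So we can divide $[0,1)$ into $N$ equal dyadic intervals $\Delta_1,\dots,\Delta_N$ such that every such $z$ is constant on each $\Delta_j$ and its pieces $s_j=z\mathbf 1_{\Delta_j}$ satisfy
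$$\|s_j\|\le ab .$$

Let $\mathcal Z$ be the space of rows in the first $m$ columns that are constant on each $\Delta_j$. Let $w$ have $1+\dim\mathcal Z$ columns. Identify $\mathbb R^{1+\dim\mathcal Z}$ isometrically with $\mathbb R\oplus\mathcal Z$, and let $\pi$ be the projection onto $\mathcal Z$. Thus each value $w_i(\tau)$ encodes a row $\pi w_i(\tau)\in\mathcal Z$.

Put $K=2N/b$. Choose a smooth even function $\theta$ on $\mathbb R\oplus\mathcal Z$ such that

- $\theta$ has compact support in $\{(e,s):|e|>b/5,\ \|s\|<2a\}$;
- $\theta=K$ on $\{(e,s):b/4\le e\le1,\ \|s\|\le a\}$.

For $\alpha>0$ put
$$F_\alpha(p)=\Psi\Big(\frac{1-q(p)}{\alpha}\Big).$$
For $\delta/2<\alpha<13\delta$, this function equals 1 when $\|p\|\le1/2$ and 0 when $\|p\|\ge2$. It satisfies the hypotheses of Lemma 1, with $\alpha$ as parameter.

For a real matrix $X$ with rows $X_i\in\mathbb R\oplus\mathcal Z$ and a finite set $I$ of row indices, define the operator
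$$Q_{X,I}=\prod_{i\in I}\theta(X_i)\,P_{\pi X_i}.$$
It involves translations of $v$ only. Now define

$$f(p)=\int\sum_I\big(Q_{w(\tau),I}F_{\alpha(w,\tau,I)}\big)(p)\,\Lambda_w(d\tau),\qquad \alpha(w,\tau,I)=\lambda-\delta\sum_{i\in I}|w_i(\tau)|^2.\tag{9}$$

The sum is finite, and $\delta\le\alpha\le\lambda$ wherever $\Lambda_w$ has positive density. The term $I=\varnothing$ equals $\Psi(\sigma)$, where
$$\sigma=\sigma(p)=\frac{1-q(p)}{\lambda}.$$
Write $f=\Psi(\sigma)+g$. We need three facts.

**(F1)** *Every term of (9) vanishes if $\|w\|\ge2$.*

At every point with this $w$ we have $q\ge\|w\|^2/2>1+\lambda$, so $F_\alpha=0$ there.

**(F2)** *If $g(p)\ne0$, then $|\sigma(p)|\le1-b^2/350$.*

By (F1), $\|w\|<2$, so $\lambda\le7\delta$. Consider a nonzero term of (9) with $|I|=\ell\ge1$. Then
$$\ell b^2/25\le\sum_{i\in I}|w_i(\tau)|^2\le6,$$
and in particular $2a\ell<1$. The term is a linear combination, with coefficients summing to zero, of values of $F_\alpha$ within distance $2a\ell$ of $p$. So $F_\alpha$ is not constant on that ball, and the ball contains a point $p'$ with $|q(p')-1|\le\alpha$. By (5), $\|p'\|<2$, $\|p\|<3$, and
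$$|q(p)-1|\le\alpha+18a\ell\le\lambda-\frac{\ell\delta b^2}{25}+\frac{\ell\delta b^2}{50}\le\lambda-\frac{\delta b^2}{50}.$$
Dividing by $\lambda\le7\delta$ proves (F2).

**(F3)** *The function $g$ is tame on $\{\|p\|<3\}$, and its $C^2$ norm there tends to 0 as $M\to\infty$.*

We have $Z(w)g(p)=\int_0^1\mathcal G(p,w(\tau))\,d\tau$, where
$$\mathcal G(p,X)=\chi(|X|^2-\|w\|^2)\sum_{I\ne\varnothing}\big(Q_{X,I}F_{\lambda-\delta\sum_{i\in I}|X_i|^2}\big)(p),$$
understood as zero where the cutoff vanishes. Near the support of the cutoff we have $|X|<4$, and the index of $F$ lies in $(\delta/2,13\delta)$. Near a given such $X$, only the rows with $|X_i|\ge b/10$ can contribute, and there are at most $1600/b^2$ of them. So, locally, both the number of terms and the sizes $|I|$ are bounded independently of $M$. By Lemma 1 and (T1), $\mathcal G$ is tame with $C^2$ norm $O(M^{-1/2})$. Now apply (T3) to $\mathcal G$ and to $Z$, and use $Z\ge1/10$.

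### Step 3. The new norm

Choose a smooth $\psi$ with compact support in $(-1,1)$ that equals 1 where $|\sigma|\le1-b^2/350$. For small $|t|$, the function
$$\Xi(\sigma,t)=\psi(\sigma)\big[\Psi^{-1}(\Psi(\sigma)+t)-\sigma\big],$$
taken to be zero off the support of $\psi$, is $C^3$ with bounded derivatives. It satisfies $\Xi(\sigma,0)=0$.

By (5), $\sigma>1$ when $\|p\|\le3/4$, and $\sigma<-1$ when $\|p\|\ge3/2$. Hence (F2) and (F3) give $\sup_S|g|\to0$ as $M\to\infty$. For large $M$ we may therefore define $\tilde\sigma=\sigma+\Xi(\sigma,g)$ on all of $S$. By (F2),

$$\Psi(\tilde\sigma)=f.\tag{10}$$

The function $\lambda\,\Xi(\sigma,g)$ is tame on $\Omega$, and its $C^2$ norm tends to 0. Indeed, each term in the chain rule contains either a derivative of $g$ or one of $\Xi,\partial_\sigma\Xi,\partial_\sigma^2\Xi$, and these three are $O(|g|)$. Fix $M$ so that this norm is at most $\gamma(b)/2$. Put
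$$G=\lambda\big[\eta(U(d))-\Xi(\sigma,g)\big].$$
Since $1-q=\lambda\sigma$,

$$B:=\{q+G\le1\}=\{p:\eta(U(d))\le\tilde\sigma(p)\}.\tag{11}$$

We check the hypotheses of Lemma 2.

- The bound on $G$ follows from (8) and the choice of $M$.
- The inclusions (6) hold because $|\eta|\le1$ and $\tilde\sigma=\sigma$ when $|\sigma|>1$.
- $G$ is even, because $q,\phi,\theta$ are even and
$$(P_{-s_1}\cdots P_{-s_\ell}F_\alpha)(-p)=(P_{s_1}\cdots P_{s_\ell}F_\alpha)(p).$$
- $G$ is $(n+M)$-symmetric. Each $Q_{X,I}F_\alpha$ has this property, and interchanging rows only reindexes the sums defining $U$ and $f$.
- $G$ depends on $o$ only through $\|o\|$.

Lemma 2 now gives the required $q'$, with $B=\{q'\le1\}$.

### Step 4. The kernels

For $s\in\mathcal Z$ with $\|s\|\le ab$, put
$$\xi(s)=\big(\sqrt{b^2-\|s\|^2},\,s\big)\in\mathbb R\oplus\mathcal Z .$$
Also fix $\xi_*=(0,s_*)$ with $\|s_*\|=b$. All these vectors have length $b$. For $1/2\le t\le1/b$,

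$$\theta(t\xi(s))=K,\qquad \pi(t\xi(s))=ts,\qquad\theta(t\xi_*)=0.\tag{12}$$

Let $u$ be uniform on $[0,1]^8$ and let $i_1,\dots,i_N$ be uniform on $\{n+1,\dots,n+M\}$, all independent. Given $(y,z)\in\Sigma$, with pieces $s_j=z\mathbf 1_{\Delta_j}$, put
$$Y_j=\sum_{l\le j}s_l^{[i_l]},\qquad z_{>j}=\sum_{l>j}s_l .$$
We write rows in the block form $(v,d,w,o)$ and regard real vectors as constant rows. Define
$$\begin{aligned}
\mathsf A(y,z;\cdot)&=\text{law of }\big(y+Y_N,\ (0,\ \sqrt2\,b\,\omega(u),\ 0,\ 0)\big),\\
\mathsf D_j(\xi)&=\text{law of }\big(y+Y_{j-1},\ (z_{>j},\ b\,\omega(u),\ \xi,\ 0)\big),\\
\mathsf C(y,z;\cdot)&=\frac1K\sum_{j=1}^N\big(\mathsf D_j(\xi_*)-\mathsf D_j(\xi(s_j))\big).
\end{aligned}$$
The pairs that occur form a configuration set $\Sigma'$. Property 2 holds because $2N/K=b$. Properties 3 and 4 hold because the pieces $s_j$ have disjoint supports and each $Y_j$ is orthogonal to $y$.

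### Step 5. Integrating out the tail

It remains to prove property 1. Let $\mu$ be $(q,R)$-null and put $\mu'=(\mathsf A+\mathsf C)\mu$. By homogeneity, we must show that

$$\int V_{tz'}\mathbf 1_B(x+ty')\,d\mu'(y',z')=0\qquad\text{for all }x\in S,\ t\ge1/R'.\tag{13}$$

If $t>1/b$, then $\|tz'\|>\sqrt2$ on $\Sigma'$. By (5) applied to $q'$, we have $B\subset\{\|p\|\le\sqrt2\}$, so the integrand vanishes. Assume from now on that $1/R'\le t\le1/b$.

Write $x=(v,d,w,o)$, and fix $k>n+M$ beyond all nonzero rows of $x$. For $b/2\le\varrho\le2$, $\xi\in\mathbb R\oplus\mathcal Z$, and any $v'$ in the first $m$ columns, define the tail average
$$\Phi_{\varrho,\xi}(v')=\int_{[0,1]^8}\mathbf 1_B\big(v',\ d+(\varrho\,\omega(u))^{[k]},\ w+\xi^{[k]},\ o\big)\,du .$$
The function $\tilde\sigma$ depends on the second block only through its norm, so it is constant in this integral. By (7), (11), the periodicity of $\eta$, and (10),

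$$\Phi_{\varrho,\xi}(v')=f\big(v',\ d+(\varrho\,\omega(0))^{[k]},\ w+\xi^{[k]},\ o\big).\tag{14}$$

In every case that we need, $\varrho^2+|\xi|^2=2t^2b^2$. Let $\tilde F_\alpha(v')$ be the common value of $F_\alpha$ at points whose first block is $v'$ and whose other blocks have total squared norm $\|d\|^2+\|w\|^2+\|o\|^2+2t^2b^2$. By (A2), this is a well-defined $n$-symmetric function of $v'$. Put $\Phi=\Phi_{\sqrt2tb,\,0}$. By (9) and (14),

$$\Phi=\int\sum_{I\not\ni k}Q_{w(\tau),I}\,\tilde F_{\alpha(w,\tau,I)}\ \Lambda_w(d\tau).\tag{15}$$

We prove two identities.

*First identity.* For $s\in\mathcal Z$ with $\|s\|\le ab$,

$$\Phi_{tb,\,t\xi(s)}-\Phi_{tb,\,t\xi_*}=K\,P_{ts}\Phi.\tag{16}$$

Expand both terms on the left by (14) and (9). The new constant row leaves $\Lambda_w$ unchanged, and it increases $\lambda$ by $\delta t^2b^2$ in both cases. So the terms with $k\notin I$ cancel.

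By (12), the terms with $k\in I$ vanish for $t\xi_*$, while for $t\xi(s)$ they contain the factor $KP_{ts}$. In these terms the increase of $\lambda$ is subtracted again in the definition of $\alpha$, so the index of $\tilde F$ is $\alpha(w,\tau,I\setminus\{k\})$. By (15), their sum is $KP_{ts}\Phi$. This proves (16).

*Second identity.*

$$\int V_{tz}\Phi(v+ty)\,d\mu(y,z)=0.\tag{17}$$

If $\|w\|\ge2$, then $\Phi=0$ by (F1). Otherwise all the indices in (15) satisfy $\alpha\le7\delta$. Consider the operator
$$\mathcal NF(p)=\int V_{tz}F(p+ty)\,d\mu(y,z).$$
Since $\mu$ is $(q,R)$-null, $\mathcal N$ annihilates $\mathbf 1_{\{q\le r^2\}}$ for $0<r\le tR$. By (8), $tR\ge\sqrt{1+7\delta}$. Since
$$F_\alpha=\int_{[0,1]^8}\mathbf 1_{\{q\le1-\alpha\eta(u)\}}\,du,$$
we get $\mathcal NF_\alpha=0$. The operator $\mathcal N$ translates only the first block, so $\mathcal N\tilde F_\alpha=0$ as well. Finally, $\mathcal N$ commutes with every $P_s$, so (15) gives $\mathcal N\Phi=0$. This proves (17).

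Now fix $(y,z)\in\Sigma$. By (16), the integral of $V_{tz'}\mathbf 1_B(x+ty')$ against $(\mathsf A+\mathsf C)(y,z;\cdot)$ equals

$$\mathbb E\,\Phi(v+ty+tY_N)-\sum_{j=1}^N\mathbb E\,\big(V_{tz_{>j}}P_{ts_j}\Phi\big)(v+ty+tY_{j-1}).\tag{18}$$

Put $E_j=\mathbb E\,(V_{tz_{>j}}\Phi)(v+ty+tY_j)$. The first term of (18) is $E_N$. By $P_s=T_s-V_s$ and (2), the $j$-th summand is $E_j-E_{j-1}$. So (18) telescopes to
$$E_0=V_{tz}\Phi(v+ty).$$
Integrating against $\mu$ and using (17) proves (13). ∎

## 4. Proof of the theorem

For $k\ge1$ put
$$b_k=2^{-k}\varepsilon,\qquad \beta_k=\sum_{j\ge k}b_j,\qquad R_k=\tfrac32+2^{-k}.$$
Start with $q_1=\|\cdot\|^2$, which is 0-admissible.

At stage $k$, let $\Sigma_k$ consist of the configuration set produced at the previous stage, if any, and three further points $(0,z_k^0)$, $(0,z_k^1)$, $(0,z_k^2)$. Here $\|z_k^0\|=3$. The rows $z_k^1$ and $z_k^2$ both have norm $10\beta_k$. Each lies in a single column, and these two columns are distinct and beyond the number $m$ in (A2) for $q_k$. Then both measures

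$$\delta_{(0,z_k^0)}\qquad\text{and}\qquad\delta_{(0,z_k^1)}-\delta_{(0,z_k^2)}\tag{19}$$

are $(q_k,R_k)$-null. For the first, this holds because $V_{z_k^0}q_k\ge9/2>R_k^2$. For the second, it follows from (A2).

Apply Proposition 3 to $q_k,b_k,R_k,R_{k+1},\Sigma_k$. This gives $q_{k+1}$, kernels $\mathsf A_k$ and $\mathsf C_k$, and the next configuration set.

**The norm.** The functions $q_k$ converge uniformly on bounded subsets of $S$. By (5), the limit extends to a continuous function $q_\infty$ on $H$. It is even and 2-homogeneous, and it satisfies (1) in place of $\|\cdot\|_*^2$. In particular it is convex, and it is positive away from 0. So $\|\cdot\|_*=\sqrt{q_\infty}$ is a norm satisfying (1).

**The measures.** Fix a stage $l$ and let $\mu_l$ be either measure in (19) with $k=l$. For $k\ge l$, define
$$\mu_{k+1}=(\mathsf A_k+\mathsf C_k)\mu_k .$$
Each $\mu_k$ is $(q_k,R_k)$-null. Put $\nu_l=\mu_l$ and $\nu_{k+1}=\mathsf C_k\mu_k$. By induction and property 2,

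$$\mu_k=\sum_{j=l}^k\mathsf A_{k-1}\cdots\mathsf A_j\,\nu_j,\qquad\sum_{j>l}\|\nu_j\|_{TV}\le(e^{\beta_l}-1)\|\mu_l\|_{TV}.\tag{20}$$

Start a Markov chain $(y_k,z_k)_{k\ge j}$ at a point of $\Sigma_j$, with transition kernels $\mathsf A_k$. By property 4,
$$\|y_{k+1}-y_k\|=\|z_k\|=\sqrt2\,b_{k-1}\qquad(k>j).$$
So $z_k\to0$, and $y_k$ converges in $H$. Let $\mathsf L_j$ be the Markov kernel from $\Sigma_j$ to $H$ that gives the law of the limit. Define
$$\mu_\infty=\sum_{j\ge l}\mathsf L_j\nu_j .$$
By (20), this is a finite signed Borel measure on $H$. Its total mass equals that of $\mu_l$, since every later $\nu_j$ has mass 0.

Let $\varphi$ be continuous on $[0,\infty)$ and zero on $[2,\infty)$, and let $x\in S$. The image of $\mu_k$ under $(y,z)\mapsto V_zq_k(x+y)$ vanishes on every interval $[0,r^2]$ with $0<r\le R_k$. It therefore vanishes on all Borel subsets of $[0,2]$. By (20) and dominated convergence,
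$$\int_H\varphi(q_\infty(x+y))\,d\mu_\infty(y)=\lim_{k\to\infty}\int_{\Sigma_k}\varphi\big(V_zq_k(x+y)\big)\,d\mu_k(y,z)=0 .$$
By continuity, the left side vanishes for every $x\in H$. So the image of $\mu_\infty$ under $y\mapsto\|x+y\|_*^2$ vanishes on all Borel subsets of $[0,2)$. Hence *$\mu_\infty$ vanishes on every open or closed $\|\cdot\|_*$-ball of radius at most 1.*

**Proof of (a).** Take $\mu_l=\delta_{(0,z_l^1)}-\delta_{(0,z_l^2)}$. Then $\mu_\infty(H)=0$. By property 3, $\mu_\infty$ is concentrated on $\{\|y\|^2\le102\beta_l^2\}$.

Let $c$ be the column of $z_l^1$, and let $E$ be the set of $y\in H$ whose $c$-th column has norm greater than $5\beta_l$. After one step of the chain, this column has norm $10\beta_l$ if the chain starts at $(0,z_l^1)$, and norm 0 if it starts at $(0,z_l^2)$. The later steps have total length at most $\sqrt2\,\beta_l$. So $\mathsf L_l\mu_l(E)=1$, and (20) gives
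$$\mu_\infty(E)\ge1-2(e^{\beta_l}-1).$$
For large $l$, the measure $\mu_\infty$ is therefore nonzero and concentrated on $\{\|y\|_*\le\rho\}$. Its positive and negative parts have equal mass. Normalizing them proves (a).

**Proof of (b).** Take $\mu_l=\delta_{(0,z_l^0)}$. Then $\mu_\infty(H)=1$, so the positive part of $\mu_\infty$ has mass at least 1. By (20), the negative part has mass at most $e^{\beta_l}-1$, which is less than $\rho$ for large $l$. Dividing both parts by the mass of the positive part proves (b). ∎

## 5. Remarks

1. Convolving the two measures in (a) with a nondegenerate Gaussian measure gives two probability measures of full support that still agree on all balls of radius at most 1. They remain distinct, because a Gaussian characteristic functional has no zeros.

2. Every Banach space with a complemented subspace isomorphic to $\ell_2$, for example $L_p[0,1]$ with $1<p<\infty$, has an equivalent norm for which small balls do not determine measures. Indeed, a ball in $(H,\|\cdot\|_*)\oplus_2Y$ meets $H$ in the empty set, a point, or a ball of no larger radius.

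3. The measures in (a) have bounded support. We do not know whether they can be chosen with compact support.
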